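\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathcal D}
\newcommand{\veps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ORC}{\mathrm{ORC}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Ollivier's Ricci Curvature on metric measure spaces:\\ equivalence with the RCD condition and recovery of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
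\maketitle

\begin{abstract}
\noindent Let $(X,d,\m)$ be an infinitesimally Hilbertian length space. We study the relationship between Ollivier's Ricci curvature of Brownian motion on $X$ and the curvature-dimension conditions of Lott, Sturm and Villani. Under a first order assumption, which is automatic on doubling spaces with a Poincar\'e inequality, we prove that Ollivier's curvature is at least $K$ if and only if $X$ is an $\RCD(K,\infty)$ space. No a priori curvature bound is required. The assumption holds on every $\RCD$ space, and an example shows that it cannot be removed. We also prove that Ollivier's two-time contraction condition characterizes $\RCD^*(K,N)$ with the exact value of $N$. For Brownian motion, this answers two questions of Ollivier. As an application, curvature lower bounds for proximity graphs on data clouds force a non-smooth underlying space to be $\RCD$.
\end{abstract}

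\noindent\textbf{Keywords:} Ollivier-Ricci curvature, RCD spaces, Wasserstein contraction, heat flow, continuum limits

\noindent\textbf{MSC Classification:} 53C23, 49Q22, 60J60, 31C25

\section{Introduction}

Optimal transport offers two ways of giving meaning to a lower Ricci bound on a non-smooth space. Ollivier \cite{Ol09} asks that a random walk contract the $1$-Wasserstein distance $W_1$. Lott--Villani \cite{LV} and Sturm \cite{St} ask that the entropy be convex along $2$-Wasserstein geodesics. The Riemannian version of the latter requirement is the \emph{RCD condition} \cite{AGS14b}. Ollivier's condition can be verified by exhibiting a coupling, and on a graph it can be computed from data. The RCD condition, in turn, yields sharp functional inequalities and a rich structure theory.

On a smooth manifold the two conditions agree \cite{vRS}. On a non-smooth space, $\RCD(K,\infty)$ implies that the heat flow contracts $W_p$ for every $p\in[1,\infty]$ \cite{Sa}, and contraction of $W_2$ implies $\RCD(K,\infty)$ \cite{AGS15}. Ollivier's condition is the case $p=1$, the weakest in this scale. It controls only global Lipschitz constants, whereas the RCD condition is a pointwise gradient estimate. We address the following two questions, which are Problems K and R of \cite{Ol10} posed for the Brownian motion of the space.

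\begin{problem}\label{prob1}
If Brownian motion on $X$ has Ollivier curvature at least $K$, does $X$ have Ricci curvature at least $K$ in the sense of Lott, Sturm and Villani?
\end{problem}

\begin{problem}\label{prob2}
Ollivier's $L^2$ Bonnet--Myers theorem compares two walks run for different times. Is the constant in that comparison a dimension, in the sense of the curvature-dimension condition?
\end{problem}

We show that there is exactly one obstruction: Brownian motion may fail to move at full speed along geodesics. When this is excluded, as it is on every doubling space with a Poincar\'e inequality, both answers are positive and no constant is lost.

Our method adapts an idea of Garc\'ia Trillos and Weber \cite{GTW}. To obtain global curvature bounds on random geometric graphs, they bend the distance with a \emph{profile function}. The first order term of the profile still records curvature, while its shape near the origin takes care of very close pairs. They then follow the heat flow at a pair of points realizing the Lipschitz seminorm. We also apply the $W_1$ estimate to a bent quantity at an extremal pair, and we use two profiles. The first is the Gaussian quantile function, which acts on the values of the solution. Its second order term is a multiple of $|\nabla v|^2$, where $v$ is the bent solution, and our main technical point is that $|\nabla v|$ can be evaluated at an extremal pair without any smoothness. The second profile flattens the transport cost near the diagonal, where the two-time condition degenerates.

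\subsection{Outline}

Section \ref{sec:back} contains the definitions and the known results that we use. In section \ref{sec:dist} we introduce our first order assumption. The main results are stated in section \ref{sec:main}, and related literature is discussed in section \ref{sec:related}. The proofs are in section \ref{sec:proofs}. Section \ref{sec:app} gives applications, and section \ref{sec:concl} concludes.

\section{Background and Notation}\label{sec:back}

\subsection{Notions from Metric Measure Geometry}

Throughout, $(X,d)$ is a complete separable length space with more than one point. The Borel measure $\m$ has full support and satisfies $\m(B(o,r))\le Ce^{Cr^2}$ for some $o\in X$. We write $\Lip f$ for the Lipschitz constant of $f$, $\Lip_b$ for the bounded Lipschitz functions, and
\[ \lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}. \]
The minimal weak upper gradient is denoted by $|\nabla f|$. For Lipschitz $f$ it satisfies $|\nabla f|\le\lip f$ a.e.

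We assume that $X$ is \emph{infinitesimally Hilbertian}, that is, $\int|\nabla f|^2d\m$ is a quadratic form on $W^{1,2}$. Then $\langle\nabla f,\nabla g\rangle$ is local and obeys the chain and Leibniz rules. The generator $\Delta$ of the form defines a symmetric Markov semigroup $P_t=e^{t\Delta}$; see \cite{AGS14a,AGS14b}. By \cite[Theorem 4.20]{AGS14a}, $P_t$ preserves mass, and for Lipschitz $\varphi\ge0$ with bounded support the Fisher information of $P_s\varphi$ is integrable on bounded time intervals. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fisher}
\int_0^t\!\!\int|\nabla P_s\varphi|\,d\m\,ds<\infty .
\end{equation}
All these standing assumptions hold on every $\RCD(K,\infty)$ space with full support.

\subsection{Ollivier's Ricci curvature}

\begin{definition}
Let $K\in\R$. The space $X$ satisfies $\ORC(K,\infty)$ if, for every $f\in\Lip_b$ and $t>0$, the function $P_tf$ has a representative with $\Lip P_tf\le e^{-Kt}\Lip f$.
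\end{definition}

We always use this representative, and for $s,t\ge0$ we set
\begin{equation}\label{eq:W1}
W_1(p_s^x,p_t^y):=\sup\{P_sf(x)-P_tf(y):\ f\in\Lip_b,\ \Lip f\le1\}.
\end{equation}
When the heat kernel measures $p_s^x,p_t^y$ exist, this is their $1$-Wasserstein distance, by Kantorovich--Rubinstein duality. Thus $\ORC(K,\infty)$ is Ollivier's condition $W_1(p_t^x,p_t^y)\le e^{-Kt}d(x,y)$. Next, put $\vartheta(s,t):=(s+\sqrt{st}+t)/3$.

\begin{definition}
Let $1\le N<\infty$. The space $X$ satisfies $\ORC(K,N)$ if it satisfies $\ORC(K,\infty)$ and, as $s+t\to0$ with $s,t\ge0$,
\begin{equation}\label{eq:twotime}
W_1(p_s^x,p_t^y)\le\big(1-K\vartheta(s,t)\big)d(x,y)+\frac{(N-1)(\sqrt s-\sqrt t)^2}{d(x,y)}+o(s+t),
\end{equation}
uniformly for $d(x,y)$ in compact subsets of $(0,\infty)$.
\end{definition}

\begin{remark}
The condition in \cite{Ol09} has $\min(s,t)$ in place of $\vartheta(s,t)$. That version implies \eqref{eq:twotime}: split an almost minimizing path into $k$ equal pieces, interpolate the square roots of the times linearly, add the $k$ estimates, and let $k\to\infty$ after $s+t\to0$. For $K\ge0$ the two versions are therefore equivalent.
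\end{remark}

\subsection{The RCD conditions}

Put $\sigma_t^2:=2\int_0^te^{2Ks}ds$. We use the following known facts.

\begin{itemize}
\item[(F1)] \cite{AGS15} $X$ is $\RCD(K,\infty)$ if and only if every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative and
\begin{equation}\label{eq:BE}
|\nabla P_tf|^2\le e^{-2Kt}P_t(|\nabla f|^2)\quad\text{a.e., for all }f\in W^{1,2},\ t>0.
\end{equation}

\item[(F2)] \cite{AGS14b,AGS15,BGL14} An $\RCD(K,\infty)$ space has heat kernel measures $p_t^x$. They are $W_2$-continuous in $t\ge0$, and $W_2(p_t^x,p_t^y)\le e^{-Kt}d(x,y)$. For bounded Borel $f$, the function $P_tf(x)=\int f\,dp_t^x$ is Lipschitz with constant at most $\|f\|_\infty/\sigma_t$. For $f\in\Lip_b$ and every $x$,
\begin{equation}\label{eq:locP}
\sigma_t^2\,(\lip P_tf(x))^2\le\Var_{p_t^x}f\le e^{-2Kt}\sigma_t^2\,P_t(|\nabla f|^2)(x).
\end{equation}
For $1$-Lipschitz $f$ and $\lambda>0$,
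\begin{equation}\label{eq:conc}
p_t^x\Big\{f\ge\int f\,dp_t^x+\lambda\Big\}\le\exp\Big(-\frac{\lambda^2}{4te^{2|K|t}}\Big).
\end{equation}

\item[(F3)] \cite[Theorem 7]{EKS} $X$ is $\RCD^*(K,N)$ if and only if it is $\RCD(K,\infty)$ and, for all $x,y$ and $s,t>0$, with $\vartheta=\vartheta(s,t)$,
\begin{equation}\label{eq:EKS}
W_2^2(p_s^x,p_t^y)\le e^{-2K\vartheta}d(x,y)^2+2N(\sqrt s-\sqrt t)^2\int_0^1e^{-2K\vartheta r}dr .
\end{equation}
Such a space is geodesic. For finite $\m$ and $N>1$, $\RCD^*(K,N)$ coincides with $\RCD(K,N)$ \cite{CMi}.
\end{itemize}

\section{Distance-like functions over $X$}\label{sec:dist}

\subsection{Laplacian bounds}

For $f\in\Lip_b$ and $F\in L^\infty$, we write $\Delta f\le F$ if $-\int\langle\nabla f,\nabla\varphi\rangle d\m\le\int F\varphi\,d\m$ for all nonnegative $\varphi\in W^{1,2}$ with bounded support. The relations $\Delta f\ge F$ and $\Delta f=F$ are defined accordingly.

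\begin{lemma}\label{lem:weak}
Let $f\in\Lip_b$ and $F\in L^\infty$.
\begin{enumerate}
\item For $\varphi$ as above, $t^{-1}\int\varphi\,(P_tf-f)\,d\m\to-\int\langle\nabla f,\nabla\varphi\rangle d\m$ as $t\to0$.
\item If $\Delta f\le F$, then $P_tf\le f+\int_0^tP_sF\,ds$ a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be Lipschitz with bounded support, and equal to $1$ near the support of $\varphi$. The first statement holds for $\chi f\in W^{1,2}$. By mass preservation, the remaining term satisfies
\[ \Big|\int(1-\chi)fP_t\varphi\,d\m\Big|\le\|f\|_\infty\int\chi\,(\varphi-P_t\varphi)\,d\m . \]
This is $o(t)$ because $\langle\nabla\chi,\nabla\varphi\rangle=0$.

For the second statement let $\varphi$ be Lipschitz, and let $\chi_R$ be $1$-Lipschitz cutoffs equal to $1$ on $B(o,R)$. Testing $\Delta f\le F$ with $\chi_RP_s\varphi$ gives
\begin{align*}
\int\chi_Rf\,(P_t\varphi-\varphi)\,d\m&=-\int_0^t\!\!\int\langle\nabla(\chi_Rf),\nabla P_s\varphi\rangle\,d\m\,ds\\
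&\le\int_0^t\!\!\int F\chi_RP_s\varphi\,d\m\,ds+C\int_0^t\!\!\int_{X\setminus B(o,R)}\big(P_s\varphi+|\nabla P_s\varphi|\big)\,d\m\,ds .
\end{align*}
Let $R\to\infty$ and use \eqref{eq:fisher}.
\end{proof}

\subsection{The eikonal assumption}

We call $y$ a \emph{ray point} of a $1$-Lipschitz function $w$ if $\sup_{B(y,r)}w=w(y)+r$ for all small $r>0$.

\begin{assumption}\label{ass:E}
If $w\in\Lip_b$ is $1$-Lipschitz and $\Delta w\ge-C$ for some constant $C$, then $|\nabla w|=1$ at $\m$-almost every ray point of $w$.
\end{assumption}

The assumption involves neither $K$ nor $N$. We call $X$ a \emph{PI space} if $\m$ is locally doubling and a local $(1,2)$-Poincar\'e inequality holds.

\begin{lemma}\label{lem:E}
Assumption \ref{ass:E} holds on every PI space, and on every $\RCD(K,\infty)$ space.
\end{lemma}

\begin{proof}
At a ray point $\lip w=1$. On a PI space $|\nabla w|=\lip w$ a.e.\ by Cheeger's theorem \cite[Theorem 6.1]{Ch}, which proves the first claim.

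Now let $X$ be $\RCD(K,\infty)$. Put $\xi:=|\nabla w|^2$, $r:=t^{3/4}$ and $e_t:=P_tw-w+Ct$. By Lemma \ref{lem:weak}, $e_t\ge0$ and $e_t/r\to0$ in $L^1$ on bounded sets. Let $y$ be a ray point and $z\in B(y,r)$. Integrating \eqref{eq:locP} along a path of length less than $r$, and using $\Lip P_t\xi\le1/\sigma_t$, we get
\[ w(z)-w(y)\le P_tw(z)-P_tw(y)+e_t(y)\le re^{-Kt}\big(P_t\xi(y)+r/\sigma_t\big)^{1/2}+e_t(y). \]
Take the supremum over $z$ and divide by $r$. We have $r/\sigma_t\to0$, and along a sequence $t\to0$ we also have $P_t\xi\to\xi$ and $e_t/r\to0$ a.e. Hence $\xi\ge1$ at almost every ray point.
\end{proof}

\section{Main Results and Discussion}\label{sec:main}

\subsection{Curvature Lower Bounds}

Our first result answers Problem \ref{prob1}.

\begin{theorem}[Equivalence of curvature bounds]\label{thm:main}
Let $K\in\R$. The space $X$ is $\RCD(K,\infty)$ if and only if it satisfies Assumption \ref{ass:E} and $\ORC(K,\infty)$. In particular, a PI space is $\RCD(K,\infty)$ if and only if it satisfies $\ORC(K,\infty)$.
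\end{theorem}

The theorem does not assume local compactness, a non-branching property, or the existence of a heat kernel.

\subsection{Dimension Upper Bounds}

Our second result answers Problem \ref{prob2}.

\begin{theorem}[Equivalence of curvature-dimension bounds]\label{thm:dim}
Let $K\in\R$ and $1\le N<\infty$. The space $X$ is $\RCD^*(K,N)$ if and only if it satisfies Assumption \ref{ass:E} and $\ORC(K,N)$.
\end{theorem}

\begin{remark}
The $W_1$ estimate \eqref{eq:twotime} contains $N-1$, while the $W_2$ estimate \eqref{eq:EKS} contains $N$. The missing unit is the variance of the motion along the geodesic from $x$ to $y$, which $W_1$ does not detect. Both directions of the proof come down to computing this variance.
\end{remark}

\subsection{Illustration of the assumptions}

\emph{Assumption \ref{ass:E} cannot be removed.} Let $X=\R$ and $\m=dx+\delta_0$. Approximating by functions that are constant near $0$, one sees that $W^{1,2}=H^1(\R)$, that the energy is $\int|f'|^2dx$, and that $|\nabla f|(0)=0$. The standing assumptions hold, and so does the first condition in (F1). The heat flow is that of sticky Brownian motion, which is a continuous martingale. Run two copies from $x<y$ independently until they meet, and together afterwards. They stay ordered, so their expected distance remains $y-x$. Hence $\ORC(0,\infty)$ holds.

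On the other hand, $\delta_0$ and the uniform measure on $[1,2]$ both have entropy $0$. At time $t$, the unique Wasserstein geodesic between them is uniform on $[t,2t]$ and has entropy $\log(1/t)$, which is unbounded. So no Lott--Sturm--Villani bound holds.

\medskip
\emph{The walk must be adapted to the metric.} On a compact Lie group with a left-invariant metric, multiplying on the left by a random element does not increase distances. Every such walk therefore has nonnegative Ollivier curvature, although the Ricci curvature can take negative values, as on suitable Berger spheres. This is why Problem \ref{prob1} is posed for Brownian motion.

\section{Related Work}\label{sec:related}

Von Renesse and Sturm \cite{vRS} proved Theorem \ref{thm:main} for smooth manifolds. Kuwada \cite{Ku10} showed that $W_p$ contraction is dual to an $L^q$ gradient estimate, where $1/p+1/q=1$. For $p=2$, the equivalence with the RCD conditions is due to Ambrosio, Gigli and Savar\'e \cite{AGS15} and to Erbar, Kuwada and Sturm \cite{EKS}. Savar\'e \cite{Sa} passed from $p=2$ to larger $p$.

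The closest results for $p<2$ that we know of are those of Han \cite{Han} and of Braun, Habermann and Sturm \cite{BHS}. They use the second order calculus of a space that is already known to be RCD, so they improve an existing curvature bound. Cavalletti and Milman \cite{CMi} and Cavalletti and Mondino \cite{CMo} characterize finite-dimensional curvature bounds through $L^1$ transport rays, on essentially non-branching spaces. To our knowledge, the RCD condition has not previously been derived from $W_1$ contraction without smoothness or an a priori curvature bound. On graphs the situation is different: positive Ollivier curvature does not give a modified log-Sobolev inequality with a comparable constant \cite{Mu}. See \cite{BHM} for recent progress on another of Ollivier's problems in that setting.

Besides the profile functions of \cite{GTW}, we borrow several ideas. Two-point maximum principles go back to \cite{IL}, and their combination with the inverse of a one-dimensional solution appears in \cite{AC}. The Lipschitz bound for $\Phi^{-1}(P_tf)$, where $\Phi$ is the Gaussian distribution function, is known as a \emph{consequence} of curvature \cite{BL,BGL15}. Integration over level sets is used in \cite{BGL15} to derive Wasserstein contraction. The reverse Poincar\'e inequality is known to characterize curvature \cite{BGL14,KS}. Laplacian bounds are propagated through inf-convolutions on RCD spaces in \cite{MS}. Our new ingredient is Proposition \ref{prop:two}, which makes the two-point argument work under Ollivier's condition and Assumption \ref{ass:E} alone.

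\section{Proofs of the Equivalences}\label{sec:proofs}

We first prove a two-point principle, and then apply it twice. Throughout, $\Phi$ is the standard Gaussian distribution function and $Z$ is a standard Gaussian variable. The profile $\psi=\Phi^{-1}$, and any translate $\psi=\Phi^{-1}(\cdot-\eta)$, solves
\begin{equation}\label{eq:ode}
\psi''=\psi\,(\psi')^2 .
\end{equation}

\subsection{Preliminaries}

In this subsection we assume $\ORC(K,\infty)$ and Assumption \ref{ass:E}. Let
\[ \D:=\Big\{\int_0^\infty j(s)P_sf\,ds:\ j\in C_c^\infty(0,\infty),\ f\in\Lip_b\Big\}\subseteq\Lip_b . \]
The operator $P_t$ acts on $\D$ by translating $j$. So for $f\in\D$ the map $t\mapsto P_tf\in\D$ is smooth on $[0,\infty)$ in the supremum norm, and $\partial_tP_tf=\Delta P_tf\in\D$ by Lemma \ref{lem:weak}. By the chain and Leibniz rules, any smooth function $H$ of finitely many elements of $\D$ belongs to $\Lip_b$ and has bounded Laplacian. For such $H$, Lemma \ref{lem:weak} gives
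\begin{equation}\label{eq:reg}
\|P_sH-H\|_\infty\le Cs .
\end{equation}

For $i=1,2$, let $a_i>0$, let $f_i\in\D$ take values in $[0,1]$, and let $c_i:[0,T]\to(0,\infty)$ be smooth. Given a profile $\psi\in C^\infty([0,1])$, define
\[ u_i(t,\cdot):=P_{a_i^2t}f_i,\qquad v_i:=c_i\,\psi(u_i),\qquad k_i:=\frac{c_i'}{c_i}-\frac{a_i^2}{c_i^2}, \]
\[ G_t(x,y):=v_1(t,x)+v_2(t,y)-d(x,y),\qquad M(t):=\sup_{x,y}G_t(x,y). \]
We have $|G_t-G_s|\le C|t-s|$ uniformly, so $M$ is Lipschitz.

\begin{proposition}[Two-point principle]\label{prop:two}
Fix $t\in[0,T)$. Suppose there is $\gamma>0$ such that, for every pair with $G_t(x,y)>M(t)-\gamma$, we have $d(x,y)\ge\gamma$ and \eqref{eq:ode} holds at $u_1(t,x)$ and at $u_2(t,y)$. Then for every small $h>0$ there is a pair with $G_t(x,y)\ge M(t)-Ch$ and
\begin{equation}\label{eq:two}
\begin{split}
M(t+h)\le M(t)&+W_1\big(p^x_{a_1^2h},p^y_{a_2^2h}\big)-d(x,y)\\
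&+h\big(k_1(t)v_1(t,x)+k_2(t)v_2(t,y)\big)+Ch^{5/4},
\end{split}
\end{equation}
where $C$ does not depend on $h$.
\end{proposition}

\begin{proof}
We omit the argument $t$. Define
\[ w(y):=\sup_x\{v_1(x)-d(x,y)\},\qquad g:=M-v_2-w . \]
The function $w$ is bounded and $1$-Lipschitz, and $w\ge v_1$. Moreover $g(y)=M-\sup_xG_t(x,y)\ge0$.

\medskip
\textbf{Step 1:} \emph{$\Delta w\ge-C$, and hence $\Delta g\le C$.} The supremum defining $w(y)$ may be restricted to $d(x,y)\le2\|v_1\|_\infty$. For such $x$ and $s\le1$, $\ORC(K,\infty)$ and \eqref{eq:reg} give
\[ P_sw(y)\ge P_sw(x)-e^{-Ks}d(x,y)\ge P_sv_1(x)-e^{-Ks}d(x,y)\ge v_1(x)-d(x,y)-Cs . \]
Thus $P_sw\ge w-Cs$, and the claim follows from the first part of Lemma \ref{lem:weak}.

\medskip
\textbf{Step 2:} \emph{$|\nabla w|=1$ a.e.\ on $\{g<\gamma\}$.} Let $g(y)<\gamma$, and let $x_n$ be a maximizing sequence for $w(y)$. For large $n$ we have $G_t(x_n,y)>M-\gamma$, and so $d(x_n,y)\ge\gamma$. Let $r<\gamma$. Since $X$ is a length space, there are $z_n\in B(y,r)$ with $d(x_n,z_n)\le d(x_n,y)-r+1/n$. Then $\liminf w(z_n)\ge w(y)+r$. So $y$ is a ray point, and Assumption \ref{ass:E} applies.

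\medskip
\textbf{Step 3:} \emph{$\nabla g$ is small on average where $g$ is small.} Let $\delta:=\sqrt h$ and $\chi(r):=\delta(1-e^{-r/\delta})$. Testing $\Delta g\le C$ with $\chi'(g)\varphi$ gives
\[ \Delta\chi(g)\le C-\delta^{-1}e^{-g/\delta}|\nabla g|^2 . \]
Apply Lemma \ref{lem:weak} to $\chi(g)$ and to $g$. Since $0\le\chi(g)\le g$, we obtain, a.e.,
\[ \int_0^{a_2^2h}P_s\big(\mathbf 1_{\{g\le\delta\}}|\nabla g|^2\big)ds\le e\delta(g+Ch),\qquad P_s\mathbf 1_{\{g>\delta\}}\le\frac{g+Cs}{\delta}. \]
Fix $A>0$. By the Cauchy--Schwarz inequality, a.e.\ on the open set $\{g<Ah\}$,
\begin{equation}\label{eq:small}
\int_0^{a_2^2h}P_s\big(\mathbf 1_{\{g\le\delta\}}|\nabla g|+\mathbf 1_{\{g>\delta\}}\big)ds\le C\Big(h\sqrt\delta+\frac{h^2}{\delta}\Big)\le Ch^{5/4}.
\end{equation}

\medskip
\textbf{Step 4:} \emph{Linearization.} By the chain rule and \eqref{eq:ode}, a.e.\ on $\{g<\gamma\}$,
\[ a_2^2\Delta v_2=H+\frac{a_2^2}{c_2^2}\,v_2\big(|\nabla v_2|^2-1\big),\qquad H:=\partial_tv_2-k_2v_2 . \]
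On this set, Step 2 and $v_2=M-w-g$ give $\big||\nabla v_2|-1\big|\le|\nabla g|$. Both $\Delta v_2$ and $H$ are bounded on $X$. Therefore, once $\delta<\gamma$,
\[ |a_2^2\Delta v_2-H|\le C\big(\mathbf 1_{\{g\le\delta\}}|\nabla g|+\mathbf 1_{\{g>\delta\}}\big)\quad\text{a.e.\ on }X. \]
Lemma \ref{lem:weak}, \eqref{eq:small} and \eqref{eq:reg} now yield $|P_{a_2^2h}v_2-v_2-hH|\le Ch^{5/4}$ a.e.\ on $\{g<Ah\}$. The left-hand side is continuous and $\m$ has full support, so this holds at every point of that set. Since $v_2(t+h,\cdot)=v_2+hH+hk_2v_2+O(h^2)$, we get
\begin{equation}\label{eq:lin}
v_2(t+h,y)\le P_{a_2^2h}v_2(y)+hk_2v_2(y)+Ch^{5/4}
\end{equation}
for every pair with $G_t(x,y)>M-Ah$. Exchanging the two indices gives the same bound for $v_1(t+h,x)$.

\medskip
\textbf{Step 5:} \emph{Conclusion.} Choose a pair with $G_{t+h}(x,y)\ge M(t+h)-h^2$. Then $G_t(x,y)>M-Ah$ for some $A$ independent of $h$. Since $v_1\le w$ and $v_2\le M-w$, definition \eqref{eq:W1} gives
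\[ P_{a_1^2h}v_1(x)+P_{a_2^2h}v_2(y)\le M+W_1\big(p^x_{a_1^2h},p^y_{a_2^2h}\big). \]
Adding \eqref{eq:lin} and its counterpart for $v_1$ proves \eqref{eq:two}.
\end{proof}

\subsection{Proof of the curvature bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An $\RCD(K,\infty)$ space satisfies $\ORC(K,\infty)$ by (F2), and Assumption \ref{ass:E} by Lemma \ref{lem:E}. We prove the converse. The statement on PI spaces then follows from Lemma \ref{lem:E}.

\medskip
\textbf{Step 1:} \emph{The bent solution is Lipschitz.} Let $f\in\D$ take values in $[\delta,1-\delta]$, and suppose that $\int j=1$ in its representation, so that $1-f\in\D$. Choose $f_1=f$, $f_2=1-f$, $a_1=a_2=1$, a profile $\psi$ equal to $\Phi^{-1}$ near $[\delta,1-\delta]$, and
\[ c_1(t)^2=c_2(t)^2=\sigma_t^2+e^{2Kt}c_0^2 . \]
Then $k_1=k_2=K$, $v_2=-v_1$ and $M\ge0$. If $c_0>0$ is small, then $M(0)=0$.

Suppose $M(t)>0$. Since $v_1$ is bounded and Lipschitz, the pairs with $G_t>M(t)/2$ have $d(x,y)$ in a compact subset of $(0,\infty)$. So Proposition \ref{prop:two} applies. For the pair it provides, $v_1(t,x)+v_2(t,y)=M(t)+d(x,y)+O(h)$, and hence
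\[ M(t+h)\le M(t)+(e^{-Kh}-1+Kh)\,d(x,y)+KhM(t)+Ch^{5/4}. \]
The upper right derivative of $M$ is thus at most $KM$ wherever $M>0$. It follows that $M\equiv0$. Hence $\Lip\Phi^{-1}(P_tf)\le1/\sigma_t$, that is,
\begin{equation}\label{eq:harnack}
P_tf(y)\le\Phi\Big(\Phi^{-1}(P_tf(x))+\frac{d(x,y)}{\sigma_t}\Big)\qquad\text{for all }x,y .
\end{equation}

Every Borel $f:X\to[0,1]$ is an a.e.\ limit of functions $f_n$ of the above kind. The functions $P_tf_n$ are uniformly Lipschitz by \eqref{eq:harnack}, and converge to $P_tf$ in $L^1$ on bounded sets. So they converge at every point to a representative of $P_tf$ satisfying \eqref{eq:harnack}. For the same reason, the positive functional $f\mapsto P_tf(x)$ is continuous under bounded a.e.\ convergence. It is therefore given by a probability measure $p_t^x$.

\medskip
\textbf{Step 2:} \emph{The reverse Poincar\'e inequality.} Let $I:=\Phi'\circ\Phi^{-1}$. By \eqref{eq:harnack}, $\sigma_t\lip(P_t\mathbf 1_E)(x)\le I(p_t^x(E))$ for every Borel set $E$. Let $f\ge0$ be bounded. The layer cake formula and the reverse Fatou lemma give
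\[ \sigma_t\lip P_tf(x)\le\int_0^\infty I\big(p_t^x\{f>\lambda\}\big)\,d\lambda . \]
Let $F$ be a nondecreasing function such that $F(Z)$ has the law of $f$ under $p_t^x$. Since $\E[Z\mathbf 1_{\{Z>z\}}]=I(\mathbb P(Z>z))$, the integral equals $\E[ZF(Z)]$. This is at most $(\Var F(Z))^{1/2}$. Hence, for all bounded Borel $f$ and at every point,
\begin{equation}\label{eq:revP}
\sigma_t^2(\lip P_tf)^2\le P_t(f^2)-(P_tf)^2 .
\end{equation}

\medskip
\textbf{Step 3:} \emph{The gradient estimate.} Let $f\in W^{1,2}\cap L^\infty$ and $0\le\varphi\in L^1\cap L^\infty$. The function
\[ Q(s):=e^{-2Ks}\int P_s\varphi\,|\nabla P_{t-s}f|^2\,d\m \]
is continuous on $[0,t]$, and $\frac{d}{ds}\int P_s\varphi\,(P_{t-s}f)^2d\m=2e^{2Ks}Q(s)$. For $r<t$, apply \eqref{eq:revP} at time $t-r$ and integrate against $P_r\varphi$. This gives
\[ 2Q(r)\int_r^te^{2Ks}ds=\sigma_{t-r}^2e^{2Kr}Q(r)\le2\int_r^te^{2Ks}Q(s)\,ds . \]
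If $r<t$ is a maximum point of $Q$, this forces $Q$ to be constant on $[r,t]$. So $Q$ attains its maximum at $t$, and $Q(0)\le Q(t)$. Since $\varphi$ is arbitrary, \eqref{eq:BE} holds for bounded $f$, and by density for all $f\in W^{1,2}$.

Finally, let $f\in W^{1,2}\cap L^\infty$ satisfy $|\nabla f|\le1$. By \eqref{eq:BE},
\[ P_t(f^2)-(P_tf)^2=2\int_0^tP_s\big(|\nabla P_{t-s}f|^2\big)ds\le e^{-2Kt}\sigma_t^2\quad\text{a.e.} \]
The left-hand side is continuous, so the bound holds everywhere. By \eqref{eq:revP} and the length property, $\Lip P_tf\le e^{-Kt}$. Letting $t\to0$ shows that $f$ has a $1$-Lipschitz representative. Unbounded $f$ are handled by truncation, and (F1) completes the proof.
\end{proof}

\subsection{Proof of the dimension bounds}

In the next two lemmas, $X$ satisfies $\ORC(K,N)$ and Assumption \ref{ass:E}. By Theorem \ref{thm:main}, the facts in (F2) are available.

For small $r$, every $x$ has a point $y$ at distance $r$. Then \eqref{eq:twotime} with $t=0$ gives $\int d(x,\cdot)\,dp_s^x\le2r+C_rs$ for small $s$, uniformly in $x$. Together with \eqref{eq:conc}, this shows that for every $\alpha>0$ there is $c_\alpha>0$ with
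\begin{equation}\label{eq:tail}
\sup_x\,p_s^x\big(X\setminus B(x,\alpha)\big)\le e^{-c_\alpha/s}\qquad\text{for all small }s.
\end{equation}
Fix $a,b>0$ and set
\[ \theta:=\vartheta(a^2,b^2),\qquad\beta(r):=\frac{(N-1)(a-b)^2}{r}-K\theta r,\qquad\beta_\alpha(r):=\max_{|r'-r|\le\alpha}\beta(r'). \]

\begin{lemma}\label{lem:sep}
Let $J\subset(0,\infty)$ be a compact interval and $0<\alpha<\frac14\min J$. For all small $\tau$ the following holds, with $\eta:=\tau^2$. Let $r\in J$ and let $A,B$ be Borel sets with $\dist(A,B)\ge r$. If $p^x_{a^2\tau}(A)>\eta$ and $p^y_{b^2\tau}(B)>\eta$, then
\begin{equation}\label{eq:sep}
a\sqrt{2\tau}\,\Phi^{-1}\big(p^x_{a^2\tau}(A)-\eta\big)+b\sqrt{2\tau}\,\Phi^{-1}\big(p^y_{b^2\tau}(B)-\eta\big)\le d(x,y)-r+\tau\beta_{2\alpha}(r).
\end{equation}
\end{lemma}

\begin{proof}
Let $0<t_0\le\tau$, and let $j$ be a smooth probability density with compact support in $(0,t_0)$. We use Proposition \ref{prop:two} on $[0,\tau]$ with
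\[ (a_1,a_2)=(a,b),\quad f_1=\int j(s)P_s\mathbf 1_A\,ds,\quad f_2=\int j(s)P_s\mathbf 1_B\,ds,\quad c_i(t)=a_i\sqrt{2(t+t_0)} . \]
Here $f_i\in\D$ by (F2), and $k_1=k_2=0$. Take $\Lambda$ with $\Lambda\min_ic_i(0)>r+2\alpha$. Let $\psi$ be smooth and nondecreasing on $[0,1]$, with $\psi(u)=\Phi^{-1}(u-\eta)$ for $u\ge\eta+\Phi(-\Lambda)$. Then
\[ \psi\le z_\eta:=\Phi^{-1}(1-\eta)\le2\sqrt{\log(1/\tau)}, \]
so $v_i\le\alpha/2$ if $\tau$ is small.

Consider a pair with $G_t(x',y')>-r-\alpha$. Both $v_1(t,x')$ and $v_2(t,y')$ exceed $-r-2\alpha$. So both $u_1(t,x')$ and $u_2(t,y')$ exceed $\eta+\Phi(-\Lambda)$, and \eqref{eq:ode} holds at these values. For small $\tau$, \eqref{eq:tail} then forces $\dist(x',A)\le\alpha$ and $\dist(y',B)\le\alpha$. Together with $v_i\le\alpha/2$, this gives
\begin{equation}\label{eq:near}
r-2\alpha\le d(x',y')\le r+2\alpha .
\end{equation}
At $t=0$ only heat kernels at times below $t_0$ are involved. So in that case $\dist(x',A)$ and $\dist(y',B)$ tend to $0$ with $t_0$, uniformly over such pairs, and so does $c_i(0)z_\eta$. Therefore $M(0)\le-r+e_0$, where $0\le e_0\to0$ as $t_0\to0$.

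Whenever $M(t)>-r-\alpha$, Proposition \ref{prop:two} applies. By \eqref{eq:twotime} and \eqref{eq:near}, the upper right derivative of $M$ is then at most $\beta_{2\alpha}(r)$. For small $\tau$, the line $-r+e_0+t\beta_{2\alpha}(r)$ stays above $-r-\alpha$ on $[0,\tau]$, so $M$ stays below this line. In particular,
\[ G_\tau(x,y)\le-r+e_0+\tau\beta_{2\alpha}(r). \]
As $t_0\to0$, we have $\Lambda\to\infty$, $u_1(\tau,x)\to p^x_{a^2\tau}(A)$ and $u_2(\tau,y)\to p^y_{b^2\tau}(B)$. This gives \eqref{eq:sep}. The smallness conditions on $\tau$ depended only on $X,K,N,a,b,J$ and $\alpha$.
\end{proof}

We now introduce the second profile. Let $\omega:\R\to[0,\infty)$ be smooth and nondecreasing, with $\omega(0)=0$ and with $\omega'$ compactly supported in $(0,\infty)$. Let $\mathcal T_\omega$ be the optimal transport cost for the cost function $\omega(d)$, and put
\[ \mathcal L\omega:=(a-b)^2\omega''+\beta\omega' . \]

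\begin{lemma}\label{lem:step}
As $\tau\to0$, uniformly over all $x,y\in X$,
\[ \mathcal T_\omega\big(p^x_{a^2\tau},p^y_{b^2\tau}\big)\le(\omega+\tau\mathcal L\omega)(d(x,y))+o(\tau). \]
\end{lemma}

\begin{proof}
Write $\mu=p^x_{a^2\tau}$, $\nu=p^y_{b^2\tau}$ and $\ell=d(x,y)$. Let $[r_1,r_2]\subset(0,\infty)$ contain the support of $\omega'$.

\textbf{Case 1:} $\ell\notin[r_1/2,2r_2]$. Here $\omega$ is constant on a neighborhood of $\ell$ of fixed size. By \eqref{eq:tail}, any coupling has cost $\omega(\ell)+o(\tau)$.

\textbf{Case 2:} $\ell\in[r_1/2,2r_2]$. By Kantorovich duality it suffices to bound $\int\xi\,d\mu-\int\zeta\,d\nu$, where $\xi,\zeta$ are continuous with values in $[0,\|\omega\|_\infty]$ and satisfy $\xi(x')-\zeta(y')\le\omega(d(x',y'))$. Let $F_1,F_2$ be the quantile functions of $\xi$ under $\mu$ and of $\zeta$ under $\nu$. Fix a small $\alpha>0$. For $q=\Phi(z)\in(\eta,1-\eta)$, set
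\[ A:=\{\xi\ge F_1(q-\eta)\},\qquad B:=\{\zeta\le F_2(q+\eta)\}, \]
\[ R(z):=\ell+\sqrt{2\tau}(a-b)z+\tau\beta_{3\alpha}(\ell). \]
Then $\mu(A)-\eta\ge1-q$ and $\nu(B)-\eta\ge q$, so the left-hand side of \eqref{eq:sep} is at least $\sqrt{2\tau}(b-a)z$. Also $|R(z)-\ell|<\alpha$ for small $\tau$, because $|z|\le z_\eta$.

If $\dist(A,B)>R(z)$, then Lemma \ref{lem:sep}, with $J=[r_1/4,4r_2]$ and $r$ slightly larger than $R(z)$, gives $r\le R(z)$. This is a contradiction. Hence
\[ F_1(q-\eta)-F_2(q+\eta)\le\omega(\dist(A,B))\le\omega(R(z)). \]
Integrating in $q$ and expanding $\omega$ around $\ell$, we obtain
\begin{align*}
\int\xi\,d\mu-\int\zeta\,d\nu&\le\E\,\omega(R(Z))+2\eta\|\omega\|_\infty\\
&=\omega(\ell)+\tau\big((a-b)^2\omega''(\ell)+\beta_{3\alpha}(\ell)\omega'(\ell)\big)+O(\tau^{3/2}).
\end{align*}
Since $\alpha$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
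\textbf{From $\ORC(K,N)$ to $\RCD^*(K,N)$.} For $\delta\in(0,1)$, take $\omega(r)=\varrho(r^2)$ for $r\ge0$, where $\varrho$ is smooth, $\varrho'$ has compact support in $(0,\infty)$, and
\[ \varrho(0)=0,\qquad0\le\varrho'\le1,\qquad\varrho'=1\text{ on }[\delta,1/\delta],\qquad s\varrho''(s)\le\delta . \]
A logarithmic cutoff near $0$ achieves the last condition. Both $|s\varrho'(s)-\varrho(s)|$ and $s-\varrho(s)$ are at most $\delta(1+s^2)$. Therefore
\begin{align*}
\mathcal L\omega(r)&=2N(a-b)^2\varrho'(r^2)+4(a-b)^2r^2\varrho''(r^2)-2K\theta r^2\varrho'(r^2)\\
&\le2N(a-b)^2-2K\theta\,\omega(r)+C\delta(1+r^4).
\end{align*}
Fix $x,y$, let $\tau=1/n$, and put $E_i:=\mathcal T_\omega(p^x_{a^2i\tau},p^y_{b^2i\tau})$ for $0\le i\le n$. By (F2), the integral of $d^4$ under any coupling of these two measures is bounded independently of $i$, $n$ and $\delta$. Integrate Lemma \ref{lem:step} against an optimal coupling for $E_i$. The semigroup property and the convexity of $\mathcal T_\omega$ give
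\[ E_{i+1}\le(1-2K\theta\tau)E_i+\tau\big(2N(a-b)^2+C\delta\big)+o(\tau). \]
Moreover $E_0\le d(x,y)^2$ and $W_2^2(p^x_{a^2},p^y_{b^2})\le E_n+C\delta$. Letting $n\to\infty$ and then $\delta\to0$, we obtain \eqref{eq:EKS} with $s=a^2$ and $t=b^2$. Since $a,b>0$ are arbitrary, (F3) applies.

\medskip
\textbf{From $\RCD^*(K,N)$ to $\ORC(K,N)$.} By Theorem \ref{thm:main}, only \eqref{eq:twotime} needs proof, and by continuity we may take $s,t>0$. Put $\tau=s+t$, and let $\ell=d(x,y)$ range over a compact subset of $(0,\infty)$. All error terms below are uniform. Let $f\in\Lip_b$ be $1$-Lipschitz and set $S:=P_sf(x)-P_tf(y)$. We may assume $S\ge\ell-|K|\ell\tau$, since otherwise $S$ already satisfies the required bound.

Let $z$ lie on a geodesic from $x$ to $y$, at distance $\rho:=\tau^{3/4}$ from $x$. By \eqref{eq:EKS}, $P_sf(z)-P_tf(y)\le\ell-\rho+C\tau$. Hence $P_sf(x)-P_sf(z)\ge\rho-C\tau$, and some point $z'$ between $x$ and $z$ has $\lip P_sf(z')\ge1-C\tau^{1/4}$. By \eqref{eq:locP}, the standard deviation of $f$ under $p_s^{z'}$ is $\sqrt{2s}+o(\sqrt\tau)$. The same is true under $p_s^x$, because $W_2(p_s^x,p_s^{z'})\le C\rho$. By the symmetric argument, the standard deviation of $f$ under $p_t^y$ is $\sqrt{2t}+o(\sqrt\tau)$.

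Let $(Y_1,Y_2)$ be a $W_2$-optimal coupling of $p_s^x$ and $p_t^y$. The variable $f(Y_1)-f(Y_2)$ has mean $S$, absolute value at most $d(Y_1,Y_2)$, and variance at least $2(\sqrt s-\sqrt t)^2-o(\tau)$. By \eqref{eq:EKS},
\[ S^2\le\big(1-2K\vartheta(s,t)\big)\ell^2+2(N-1)(\sqrt s-\sqrt t)^2+o(\tau). \]
Taking square roots and then the supremum over $f$ gives \eqref{eq:twotime}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Self-improvement of Wasserstein contraction}

\begin{corollary}
Under Assumption \ref{ass:E}, if the heat flow contracts $W_p$ at rate $e^{-Kt}$ for one $p\in[1,\infty]$, then it does so for every $p\in[1,\infty]$. If moreover $K>0$ and $\m(X)=1$, then $\mathrm{Ent}_\m(f^2)\le\frac2K\int|\nabla f|^2d\m$ for all $f\in W^{1,2}$.
\end{corollary}

\begin{proof}
Apply the hypothesis to densities concentrated near two points. Since $W_1\le W_p$, this gives $\ORC(K,\infty)$. Both conclusions hold on $\RCD(K,\infty)$ spaces \cite{Sa,LV}, so Theorem \ref{thm:main} applies.
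\end{proof}

\subsection{Ollivier balls and data clouds}

The results of \cite{vdH,GTW} transfer curvature from a smooth manifold to a graph built on a sample. We prove a converse, for underlying spaces that need not be smooth.

\begin{assumption}\label{ass:R}
$X$ is a compact PI space and $\m$ is the $n$-dimensional Hausdorff measure, with $C^{-1}r^n\le\m(B(x,r))\le Cr^n$ for $r\le1$. For every $\delta>0$, almost all of $X$ is covered by countably many compact sets, each $(1+\delta)$-bi-Lipschitz to a subset of $\R^n$.
\end{assumption}

Closed manifolds with a continuous Riemannian metric and closed polyhedral manifolds are examples. Along a sequence $\veps\to0$, let $T_\veps:X\to X_\veps\subseteq X$ be a Borel surjection and let $d_\veps$ be a metric on $X_\veps$, such that
\[ \sup_xd(T_\veps x,x)=o(\veps),\qquad\sup|d_\veps-d|\to0,\qquad d_\veps\le C(d+\veps). \]
We allow two settings. In the first, $T_\veps$ is the identity and $d_\veps=d$. In the second, $X_\veps$ is finite. For instance, $T_\veps$ may be an $\infty$-optimal transport map onto a sample and $d_\veps$ a bent graph metric, as in \cite{GTW}. Let $\mu^\veps_x$ be the normalized restriction of $(T_\veps)_\sharp\m$ to $B(x,\veps)$, and set
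\[ \kappa_\veps(x,y):=1-\frac{W_1(\mu_x^\veps,\mu_y^\veps)}{d_\veps(x,y)}, \]
where $W_1$ is taken with respect to $d_\veps$.

\begin{theorem}\label{thm:cloud}
Under Assumption \ref{ass:R}, suppose that $\kappa_\veps(x,y)\ge K_\veps\,\veps^2/(2(n+2))$ for all distinct $x,y\in X_\veps$, where $K_\veps\to K$. Then $X$ is $\RCD(K,\infty)$.
\end{theorem}

\begin{proof}
Let $\tau:=\veps^2/(2(n+2))$ and $\mathcal Au(x):=\int u\,d\mu_x^\veps$. The operator $\mathcal A$ multiplies $d_\veps$-Lipschitz constants by at most $1-K_\veps\tau$. Fix a $1$-Lipschitz function $f$ on $X$, and $\lambda>0$ with $1+\lambda K>0$. Put $f_\veps(x):=\inf_{y\in X_\veps}\{f(y)+d_\veps(x,y)\}$. The Neumann series gives a solution of
\[ u_\veps-\frac\lambda\tau(\mathcal Au_\veps-u_\veps)=f_\veps \]
that is uniformly bounded and has $d_\veps$-Lipschitz constant at most $1/(1+\lambda K_\veps)$.

The function $U_\veps:=u_\veps\circ T_\veps$ satisfies $|U_\veps(x)-U_\veps(y)|\le C(d(x,y)+\veps)$. It is therefore a uniformly Lipschitz function plus a remainder of size $O(\veps)$. Along a subsequence, $U_\veps$ converges uniformly to some $u$ with $\Lip u\le1/(1+\lambda K)$.

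Let $b_n$ be the volume of the unit ball of $\R^n$, and set
\[ J_\veps(x,y):=\frac{\mathbf 1_{\{d(T_\veps x,T_\veps y)<\veps\}}}{b_n\veps^n},\qquad V_\veps(x):=\int J_\veps(x,y)\,d\m(y). \]
By Assumption \ref{ass:R} and the Lebesgue density theorem, $V_\veps\to1$ boundedly a.e. For Lipschitz $\varphi$, the equation for $u_\veps$ gives
\[ \int V_\veps\,(U_\veps-f_\veps\circ T_\veps)\,\varphi\,d\m+\lambda\mathcal E_\veps=0, \]
where
\[ \mathcal E_\veps:=(n+2)\iint\frac{U_\veps(y)-U_\veps(x)}{\veps}\,\frac{\varphi(y)-\varphi(x)}{\veps}\,J_\veps(x,y)\,d\m(x)\,d\m(y). \]

We claim that $\mathcal E_\veps\to\int\langle\nabla u,\nabla\varphi\rangle d\m$. Both quotients are uniformly bounded where $J_\veps\ne0$. Fix $\delta$, and choose finitely many disjoint compact pieces $S_i$ as in Assumption \ref{ass:R} whose union misses measure less than $\delta$. By the density theorem, restricting the integral to $\bigcup S_i\times S_i$ costs $O(\delta)+o(1)$.

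Identify $S_i$ with a subset of $\R^n$. Replacing $\m$ by Lebesgue measure, and the set $\{J_\veps\ne0\}$ by $\{|x-y|<\veps\}$, costs $O(\delta)\m(S_i)$ for small $\veps$. Extend $\varphi$, $u$ and the Lipschitz part of $U_\veps$ to $\R^n$ by McShane's formula with a common constant, and extend the remainder by $0$. By the density theorem again, $y=x+\veps z$ may range over all $|z|<1$ at a cost $o(1)$. For each $z$, the first quotient is bounded and converges to $z\cdot Du$ in distributions, while the second converges to $z\cdot D\varphi$ boundedly a.e. So the Euclidean integral tends to $\int_{S_i}Du\cdot D\varphi\,dx$.

For any Lipschitz $g$, we have $|\nabla g|=\lip g=\lip(g|_{S_i})$ a.e.\ on $S_i$, by Cheeger's theorem and the density theorem. This agrees with $|Dg|$ up to a factor $1+\delta$. Polarizing, summing over $i$ and letting $\delta\to0$ proves the claim.

Lipschitz functions are dense in $W^{1,2}$, so $u=(\mathrm{Id}-\lambda\Delta)^{-1}f$. Thus the resolvent multiplies Lipschitz constants by at most $1/(1+\lambda K)$. The formula $P_tf=\lim_k(\mathrm{Id}-\frac tk\Delta)^{-k}f$ gives $\ORC(K,\infty)$, and Theorem \ref{thm:main} completes the proof.
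\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that Ollivier's curvature and dimension bounds for Brownian motion are equivalent to the Riemannian curvature-dimension conditions, up to a necessary eikonal assumption. As a consequence, curvature bounds computed on proximity graphs certify the RCD condition for a non-smooth underlying space.

Some questions remain. Theorem \ref{thm:cloud} is qualitative and gives only one implication. We do not claim that the walks on balls of a singular RCD space satisfy its hypothesis. It would be useful to have a quantitative form of \eqref{eq:harnack} on the graphs themselves. Variable curvature bounds and time-dependent metrics are other natural settings for Proposition \ref{prop:two}.

\end{document}
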